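# Quasipolynomial bounds for Roth's theorem along squares and intersective polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of $\{1,\dots,N\}$ with no pattern $x,\,x+y^2,\,x+2y^2$, $y\ne0$, has density $O(\exp(-(\log N)^{\chi}))$ for some $\chi>0$. The same holds with any intersective polynomial in place of $y^2$. By Behrend's construction the bound has the right shape, and it is strong enough to find these patterns in every relatively dense set of primes. The main new ingredient is an estimate, with a power saving, for the total contribution of the major arcs with denominators of a given size.

## 1. Introduction

Our main result, in its simplest case, is the following form of Roth's theorem with square common difference.

**Theorem 1.1.** *There are constants $C,\chi>0$ such that every $A\subseteq\{1,\dots,N\}$ containing no triple $x,x+y^2,x+2y^2$ with $y\in\mathbb N$ satisfies $|A|\le CN\exp(-(\log N)^\chi)$.*

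We treat at the same time every polynomial for which such a statement can hold.

**Definition 1.2.** A nonconstant $P\in\mathbb Z[y]$ is *intersective* if it has a root modulo every positive integer.

**Theorem 1.3.** *Let $P$ be intersective. There are constants $C_P,\chi_P>0$ such that every $A\subseteq\{1,\dots,N\}$ containing no triple $x,x+P(y),x+2P(y)$ with $y\in\mathbb N$ and $P(y)\ne0$ satisfies*
$$\frac{|A|}{N}\le C_P\exp\big(-(\log N)^{\chi_P}\big).$$

For $P(y)=y$ this is the theorem of Kelley and Meka [KM]; see [BS, Ra] for better exponents. Daskalakis [Da] transferred their bound to the differences $\lfloor y^s\rfloor$ with $1<s<23/22$. Those sequences are equidistributed in residue classes. The values of a nonlinear polynomial are not, and the bounds in the literature for them are much weaker.

The qualitative form of Theorem 1.3 is contained in [Fr, BLL]. Following Green [Gr], Prendiville [Pr] obtained the density bound $(\log\log N)^{-c}$ for monomials. Peluse, Sah and Sawhney [PSS] treated $y^2-1$. Kravitz, Kuca and Leng [KKL] obtained $\exp(-(\log\log N)^c)$ when $P$ has a simple integer root, and Altman and Sawhney [AS] gave bounds whenever $P(0)=0$. We know of no bound in the literature as strong as $(\log N)^{-c}$ for any nonlinear $P$. For the two-term pattern $x,x+P(y)$, quasipolynomial bounds are due to Green and Sawhney [GS] for squares and to Adajar et al. [A+] in general, and power savings appear in [OA].

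By the prime number theorem and partial summation, Theorem 1.3 has the following consequence.

**Corollary 1.4.** *Let $P$ be intersective. Suppose that $A$ is a set of primes of positive upper relative density, or a set of natural numbers with $\sum_{n\in A}1/n=\infty$. Then $A$ contains infinitely many triples $x,x+P(y),x+2P(y)$ with $P(y)\neq0$.*

Since $\lfloor (m^b)^{a/b}\rfloor=m^a$, Theorem 1.3 and Corollary 1.4 also hold for the differences $\lfloor y^s\rfloor$, for every rational $s>0$.

### 1.1. Strategy

Let $A$ have density $e^{-L}$. The circle method expands the weighted indicator $\nu$ of the values of $P$ as $\sum_q\psi_q$, where $\psi_q$ collects the frequencies with denominator $q$. The term $q=1$ counts ordinary progressions. The $W$-trick removes those $q$ with a prime factor at most $w$, at a cost of $e^{O(w)}$ in $N$. Transference arguments need $w$ to be at least a power of the reciprocal density, whereas we can only afford $w=L^{O(1)}$. The remaining terms therefore have to be compared with the main term multiplicatively. Each of them saves only a small power of $q$, so they also have to be estimated collectively.

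In Section 3 we organize the frequencies into trees. This bounds the total contribution of all $q\simeq Q$ by $Q^{-c}$ times a sum, over the trees, of products of three $\ell^2$-norms. Section 4 proves a moment inequality by a sunflower argument. In Section 5 these tools upgrade an inverse theorem from [KKL] to a justification of the expansion of $\nu$. In Section 6 we show that the sum over trees is at most $Q^{O(\varepsilon)}$, with no loss in the density, when the set has no density increment on sumsets. Section 7 arranges this property and completes the proof.

Several ideas are borrowed. The use of trees is modelled on time-frequency analysis [LT], and their selection uses ball growing [AP]. Lemma 4.3 is a crude relative form of the level-$d$ inequality of [GS], which builds on [KLiM]. The use of dual functions in Section 5 follows [PSS]. Lemmas 6.6, 7.2 and 7.3 adapt the arguments of [KM, BS, KLoM]; see also [JLLOS].

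### 1.2. Notation

We fix $P$ of degree $k$. Reversing the progression if necessary, we assume that its leading coefficient is positive. The letters $C,c$ denote large and small positive constants which, like the constants implied by $\lesssim$, depend only on $P$. We fix $\varepsilon>0$ small in terms of $k$, with $1/\varepsilon\in\mathbb N$. The constants in $O(\varepsilon)$ are absolute.

We write $e(t)=e^{2\pi it}$, $\widehat f(\xi)=\sum_xf(x)e(-\xi x)$ and $\mu_B=1_B/|B|$. For finite $T\subseteq\mathbb T$, $\|\widehat f\|_T$ is the $\ell^2(T)$-norm of $\widehat f$. The $L^p$ and $U^3$ norms of periodic functions are normalized over a period. Our counting form is
$$\Lambda_\psi(f,g,h)=\sum_{x,z}f(x)\overline{g(x+z)}h(z)\psi(z-x).$$

Let $H_q=\frac1q\mathbb Z/\mathbb Z$, and let $H_q^*$ be its set of elements of order $q$. Given $w\ge C$, let $\mathcal R(Q)$ be the set of $q\le Q$ whose prime factors all exceed $w$, and put $\mathcal H(Q)=\bigcup_{q\in\mathcal R(Q)}H_q$. The sets $\mathcal R^\flat(Q)$ and $\mathcal H^\flat(Q)$ are defined in the same way with $q$ squarefree. An element of $\mathcal R(Q)$ has at most $J=\log Q/\log w$ prime factors, counted with multiplicity. We often use that $t^J\le Q^\varepsilon$ when $w\ge t^{1/\varepsilon}$.

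By *Bessel's inequality* we mean the following. If $\mu$ is a probability measure and $|\widehat\mu(\xi-\xi')|\le1/|\Xi|$ for all distinct $\xi,\xi'\in\Xi$, then $\|\widehat{f\mu}\|_\Xi^2\le2\int|f|^2d\mu$.

## 2. The local factors

This section isolates the properties of $P$ that we need.

**Definition 2.1.** A family $(\psi_q)_{q\in\mathbb N}$ of real functions on $\mathbb Z$ is *$w$-admissible* if $\psi_q=\prod_{p^e\|q}\psi_{p^e}$, where $\psi_{p^e}$ has all its frequencies in $H_{p^e}^*$, vanishes for $p\le w$, and satisfies
$$-1\le\psi_p\le k,\qquad \|\psi_p\|_{U^3}\lesssim p^{-1/8},\qquad \|\psi_{p^e}\|_{L^1}\le 2k\,p^{-\max(1,\,e/(3k))}\quad(e\ge2).$$

We factor $q=q_1q_2$ with $q_1$ squarefree, $q_2$ powerful and $(q_1,q_2)=1$. An admissible family satisfies $\|\psi_q\|_{L^1}\le q$ and, for $Q\ge3$,
$$\sum_{q_2\le Q}\|\psi_{q_2}\|_{L^1}\le\prod_{p\le Q}(1+C/p)\lesssim(\log Q)^C.\tag{2.2}$$
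If $\phi$ has period $u$ and we write $F^{(a)}(x)=F(ux+a)$, then
$$\Lambda_{\phi\psi}(f,g,h)=\sum_{a,a'=1}^u\phi(a'-a)\,\Lambda_{\psi^{(a'-a)}}\big(f^{(a)},g^{(a+a')},h^{(a')}\big).\tag{2.3}$$
The family $(1_{(q,u)=1}\psi_q^{(a)})_q$ is admissible whenever $(\psi_q)$ is.

Suppose that $P(y)\equiv n_0\pmod V$ is soluble. Choose $y\in\prod_p\mathbb Z_p$ by Haar measure conditioned on this congruence, and let $\bar\nu$ be the law of $(P(y)-n_0)/V$. The *family of* $(V,n_0)$ is
$$\psi_q(n)=\sum_{\zeta\in H_q^*}\widehat{\bar\nu}(\zeta)e(\zeta n).$$

**Lemma 2.4.** *Let $w\ge C$. There is a $k!$-th power $W\le e^{Cw}$ with the following property. For every $k!$-th power $U$ there is a residue class modulo $UW$, consisting of multiples of $U$, such that the family of $(UW,n_0)$ is $w$-admissible for every $n_0$ in the class.*

*Proof.* The polynomial $P$ has a root in each $\mathbb Z_p$. Near a root of multiplicity $m$, an isometric change of variable turns $P$ into $a t^m$. Hence, on some $p^{e_p}\mathbb Z_p$, the image of Haar measure under $P$ is the sum, over the roots, of its images under these monomials. For all but finitely many $p$, every $a$ is a unit and we may take $e_p=1$.

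Let $p\le w$. The measure just described is invariant under multiplication by $k!$-th powers of units. It is therefore uniform on each ball $n(1+p^C\mathbb Z_p)$ with $0\neq n\in p^{e_p}\mathbb Z_p$. Take $n=ap^{sm}$ with $s\ge0$ minimal such that $p^{e_p}U\mid n$ in $\mathbb Z_p$. Put $W=(\prod_{p\le w}p)^{Ck!}$ and require that $n_0\in n+UW\mathbb Z_p$. Then the $p$-component of $\bar\nu$ is Haar measure.

For $p>w$ we require that $n_0\in U\mathbb Z_p$. Since $U$ is a $k!$-th power, the $p$-component of $\bar\nu$ is a convex combination of images of Haar measure under polynomials $R\in\mathbb Z_p[y]$ of degree at most $k$ that are nonconstant modulo $p$. It suffices to treat one such $R$.

Clearly $-1\le\psi_p\le k$. By Weil's bound, the Fourier coefficients of $\psi_p$ are $O(p^{-1/2})$. The function $R(y)$ is nonconstant on every component of the curve $R(y)-R(y')=s$. So by Bombieri's bound for exponential sums along curves [Bo], the Fourier coefficients of $\psi_p\,\psi_p(\cdot+s)$ at nonzero frequencies are also $O(p^{-1/2})$. The coefficient at zero has mean square $\sum|\widehat{\psi_p}|^4\lesssim1/p$ in $s$. Thus $\|\psi_p\|_{U^3}^8\lesssim1/p$.

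Finally, if $p^i\|R'(y)$, then $R$ maps $y+p^{i+1}\mathbb Z_p$ uniformly onto a class modulo $p^{2i+1}$. So only those $y$ with $p^{\lfloor e/2\rfloor}\mid R'(y)$ contribute to $\psi_{p^e}$. For $e\geq2$, each such $y$ lies within $p^{-e/(3k)}$ of a root of $R'$ in $\overline{\mathbb Q}_p$. These $y$ have measure at most $kp^{-\lceil e/(3k)\rceil}$, which gives the last bound. ∎

## 3. Bounds by sums over trees

The aim of this section is to sum $|\Lambda_{\psi_q}|$ over $q$ without paying for the number of terms.

**Definition 3.1.** A *$(\tau,K)$-chain* is a sequence $B_0,\dots,B_K$ of finite symmetric sets of integers whose measures $\mu_i=\mu_{B_i}$ satisfy $\|\mu_i(\cdot+t)-\mu_i\|_{\ell^1}\le\tau^2$ whenever $|t|\le1/\tau$, or $t\in B_j$ with $j>i$. We put $S_i=\{\eta\in\mathbb T:|\widehat{\mu_i}(\eta)|>\tau\}$.

The parameter $\tau$ is always small. For example, the intervals $[-M\tau^{3i},M\tau^{3i}]$ form a chain if $M\ge\tau^{-3K-4}$. In any chain,
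$$|1-e(\eta t)|\le\tau\qquad(\eta\in S_i,\ t\in B_{i+1}).\tag{3.2}$$
Hence $S_i\pm S_i\subseteq S_{i+1}$, and $|\widehat{\mu_{i+1}}|\ge1/2$ on $S_i$. Moreover, for $q\le1/\tau$ we have $|\widehat{\mu_i}|\le\tau^2$ on $H_q\setminus\{0\}$, and each class modulo $q$ has $\mu_i$-measure $1/q+O(\tau^2)$.

**Definition 3.3.** A *forest at scale $j$* is a finite set of points $b\in\mathbb T$, each with a divisor-closed set $\mathcal D_b\subseteq\mathcal R(Q)$, such that the *trees* $T_b=b+\bigcup_{m\in\mathcal D_b}H_m$ satisfy two conditions:

1. no point lies in more than $Q^\varepsilon$ trees;
2. no two distinct points of $\Xi=\bigcup_bT_b$ differ by an element of $S_j$.

The forest is *squarefree* if every $\mathcal D_b$ lies in $\mathcal R^\flat(Q)$.

Put $f_{\xi,q}(x)=\sum_{\zeta\in H_q}\widehat f(\xi+\zeta)e(\zeta x)=q\sum_{t\equiv x\,(q)}f(t)e(-\xi t)$, and
$$\lambda_q(\xi)=\mathbb E_{x,z\bmod q}\,f_{\xi,q}(x)\overline{g_{\xi,q}(x+z)}h_{\xi,q}(z)\psi_q(z-x).$$
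Then $\lambda_q$ is $H_q$-invariant, and $\Lambda_{\psi_q}(f,g,h)=q^{-1}\int_{\mathbb T}\lambda_q$.

In the next two lemmas we are given a $(\tau,K)$-chain and a $w$-admissible family, and we assume that
$$D\ge10,\quad Q\ge w\ge D^C,\quad K\ge CD,\quad\tau\le Q^{-CD},\quad\|f\|_{\ell^2},\|h\|_{\ell^2}\le1,\quad|g|\le\mu_1.$$

**Lemma 3.4.** *For every $\mathcal Q\subseteq\mathcal R(Q)$ there is a forest at a scale $3\le j<K$, with $|\Xi|\le Q^{3D}$, such that*
$$\sum_{q\in\mathcal Q}|\Lambda_{\psi_q}(f,g,h)|\le Q^{2\varepsilon}\sum_b\int_{S_{j-1}}\sum_{q\in\mathcal Q\cap\mathcal D_b}|\lambda_q(b+\eta)|\,d\eta+Q^{3-D}.$$
*The forest is squarefree if $\mathcal Q\subseteq\mathcal R^\flat(Q)$.*

*Proof.* If $|\widehat g|<Q^{-D}$ on $\xi+H_q$, then $|g_{\xi,q}|\le Q^{1-D}$. By Cauchy–Schwarz and Parseval, such pairs $(q,\xi)$ contribute at most $Q^{3-D}$. By Bessel's inequality, $\{|\widehat g|\ge Q^{-D}\}$ is covered by at most $2Q^{2D}$ sets $\xi_s+S_1$. Partition the union of the sets $\xi_s+S_1+\mathcal H(Q)$ into pieces $\mathcal U_s\subseteq\xi_s+S_1+\mathcal H(Q)$. Give the point $\xi_s$ the weight $\sum_{q\in\mathcal Q}q^{-1}\int_{\mathcal U_s}|\lambda_q|$. We have to bound the total weight.

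*Clusters.* Let $\mathcal N_i=S_{3i}+\mathcal H(Q^{4i})$. Choose the heaviest remaining point $\xi_*$. Take the least $i\ge1$ for which the remaining weight in $\xi_*+\mathcal N_{i+1}$ is at most $Q^\varepsilon$ times that in $\xi_*+\mathcal N_i$. Then $i\le4D/\varepsilon$. Call the remaining points in $\xi_*+\mathcal N_i$ a cluster, delete all points in $\xi_*+\mathcal N_{i+1}$, and repeat. For some $i$, the clusters with that index carry at least a proportion $Q^{-2\varepsilon}$ of the weight. We keep only these and put $j=3i+2$.

For $\xi_s$ in the cluster of $\xi_*$, choose $\xi_s'\in\xi_*+\mathcal H(Q^{4i})$ with $\xi_s-\xi_s'\in S_{3i}$. Then $\mathcal U_s\subseteq\xi_s'+\mathcal H(Q)+S_{j-1}$.

*Trees.* Consider all cosets $\xi_s'+\zeta+H_q$ with $\zeta\in\mathcal H(Q)$ and $q\in\mathcal Q$. In each one choose the point $b$ for which $b-\xi_*$ has the least denominator, breaking ties by a fixed ordering of $\mathbb Q/\mathbb Z$. Put all divisors of $q$ into $\mathcal D_b$. The asserted inequality now follows from the $H_q$-invariance of $\lambda_q$. Since $\Xi\subseteq\bigcup_s(\xi_s'+\mathcal H(Q^2))$, we have $|\Xi|\le Q^{3D}$.

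*Separation.* Two distinct points of $\Xi$ from one cluster differ by a nonzero fraction with denominator at most $Q^{8i+4}\le1/\tau$, and such a fraction is not in $S_j$. If points from two clusters differed by an element of $S_j$, then some $\xi_s$ in the later cluster would lie in $\xi_*+\mathcal N_{i+1}$ for the earlier $\xi_*$. It would therefore have been deleted.

*Overlap.* Let $\xi\in\Xi$, and let $m\le Q^{4i+2}$ be the denominator of $\xi-\xi_*$. The elements of least denominator in $\xi-\xi_*+H_q$ lie in $H_m$, and hence in $\xi-\xi_*+H_{(q,m)}$. So the point chosen in $\xi+H_q$ depends only on $\xi$ and $(q,m)$. As $m$ has at most $CDJ$ prime factors, it has at most $(CD)^J\le Q^\varepsilon$ divisors not exceeding $Q$. ∎

**Lemma 3.5.** *Let $\Sigma$ be the sum of $|\Lambda_{\psi_q}(f,g,h)|$ over squarefree $q\in(Q/2,Q]$. For a squarefree forest as in Lemma 3.4,*
$$\Sigma\le Q^{-1/32+O(\varepsilon)}\sum_b\int_{S_{j-1}}\|\widehat f\|_{T_b+\eta}\|\widehat g\|_{T_b+\eta}\|\widehat h\|_{T_b+\eta}\,d\eta+Q^{3-D}.\tag{3.6}$$
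*In particular,*
$$\Sigma\le Q^{-1/32+O(\varepsilon)}\sup_\xi\|\widehat g\|_{\xi+\mathcal H^\flat(Q)}+Q^{3-D}.\tag{3.7}$$

*Proof.* Let $\phi_0,\phi_1,\phi_2$ be $q$-periodic with $L^2$-norm one, and split each at height $q^{1/32}$. The large parts have $L^1$-norm at most $q^{-1/32}$. Since $q$ is odd, the generalized von Neumann inequality for the forms $x,z,x+z,z-x$ applies to the bounded parts. Hence
$$\big|\mathbb E_{x,z}\phi_0(x)\overline{\phi_1(x+z)}\phi_2(z)\psi_q(z-x)\big|\le3q^{-1/32}\|\psi_q\|_{L^\infty}+q^{3/32}\|\psi_q\|_{U^3}\le Q^{-1/32+O(\varepsilon)}.$$

Now split the three functions in $\lambda_q(b+\eta)$ according to the denominators $m_0,m_1,m_2$ of their frequencies in $H_q$. Three frequencies contribute only if they form an arithmetic progression with difference in $H_q^*$. So each prime dividing $q$ divides at least two of the $m_i$. We may therefore write $m_0=vyz$, $m_1=vxz$, $m_2=vxy$ and $q=vxyz$. For nonnegative sequences on $\mathcal D_b$, Cauchy–Schwarz gives
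$$\sum_{v,x,y,z}a_{vyz}a'_{vxz}a''_{vxy}\le3^{3J/2}\|a\|_{\ell^2}\|a'\|_{\ell^2}\|a''\|_{\ell^2}.$$
This proves (3.6). The sets $\xi+S_{j-1}$ with $\xi\in\Xi$ are disjoint, so
$$\sum_b\int_{S_{j-1}}\|\widehat f\|_{T_b+\eta}\|\widehat h\|_{T_b+\eta}\,d\eta\le Q^\varepsilon.\tag{3.8}$$
This gives (3.7). ∎

**Proposition 3.9.** *Let $(\psi_q)$ be $w$-admissible with $w\ge C$, and let $Q\ge2$ and $M\ge Q^C$. Let $f,g,h$ be $1$-bounded, with each of $f$ and $g$ supported in an interval of length $O(M)$. Then*
$$\sum_{Q/2<q\le Q}|\Lambda_{\psi_q}(f,g,h)|\lesssim Q^{-c}M^2.$$

*Proof.* After translating, we may assume that all three functions are supported in an interval $B_1=[-CM,CM]$. We use chains of intervals and $D=10$.

First take the terms with $q_1>Q^{1/(10k)}$. Fix $q_2$ and apply (2.3) with $\phi=\psi_{q_2}$. Then apply (3.7) to each dyadic range of $q_1$; the supremum there is $O(1)$ by Bessel's inequality. Summing over $q_2$ by (2.2) gives $O(Q^{-c}M^2)$.

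Let $\mathcal Q$ consist of the other moduli in $\mathcal R(Q)\cap(Q/2,Q]$. Since $\|\psi_{q_2}\|_{L^1}\le(2k)^Jq_2^{-1/(3k)}$, the bound (2.2) gives
$$\sum_{q\in\mathcal Q}\|\psi_q\|_{L^1}^2\lesssim Q^{-1/(5k)+O(\varepsilon)}.$$
Normalize the functions as in Lemma 3.4, so that $|g_{\xi,q}|\le2$. Splitting only $f$ and $h$ by denominators, we get
$$|\lambda_q(\xi)|\le2\|\psi_q\|_{L^1}\sum_{\operatorname{lcm}(m_0,m_2)=q}\|\widehat f\|_{\xi+H_{m_0}^*}\|\widehat h\|_{\xi+H_{m_2}^*}.$$
By Cauchy–Schwarz in $(m_0,m_2)$, the inner sum in Lemma 3.4 is $\lesssim Q^{-1/(10k)+O(\varepsilon)}\|\widehat f\|_{T_b+\eta}\|\widehat h\|_{T_b+\eta}$. Now apply (3.8). ∎

## 4. Moment bounds

Throughout this section $r\ge1/\varepsilon$ is an integer and $Q\ge w\ge(r\log Q)^C$. A *sunflower* is a tuple $(q_0;\mathcal M_1,\dots,\mathcal M_r)$ with $q_0\mathcal M_l\subseteq\mathcal R^\flat(Q)$ for each $l$, such that elements of $\mathcal M_l$ and $\mathcal M_{l'}$ are coprime whenever $l\neq l'$.

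**Lemma 4.1.** *There is a family $\mathfrak S$ of at most $Q^{O(\varepsilon r)}$ sunflowers such that, for all complex numbers $z_q$,*
$$\Big|\sum_{q\in\mathcal R^\flat(Q)}z_q\Big|\le Q^{O(\varepsilon)}\max_{\mathfrak S}\min_{l\le r}\Big|\sum_{m\in\mathcal M_l}z_{q_0m}\Big|.$$

*Proof.* Subdivide each integer interval $(2^s,2^{s+1}]$ repeatedly, splitting each part into at most $\lceil2^{\varepsilon s}\rceil$ children, so that the parts of depth $1/\varepsilon$ are singletons. A *box* is a tuple $I=(I_1,\dots,I_n)$ of parts with $n\le J$. It *contains* those $q=p_1\cdots p_n\in\mathcal R^\flat(Q)$ with $p_1<\dots<p_n$ and $p_t\in I_t$. Let $z(I)$ be the sum of the corresponding $z_q$. The depth of a box is the sum of the depths of its parts. There are at most $Q^2$ nonempty boxes, and at most $Q^\varepsilon$ of them have depth zero.

Put $Y=4(r+1)J^2$ and choose $I$ to maximize $Y^{\operatorname{depth}(I)}|z(I)|$. Then $|\sum_q z_q|\le Q^{O(\varepsilon)}|z(I)|$. Let $q_0$ be the product of the primes in the coordinates of full depth, and call the other coordinates *free*. A *sub-box* is obtained by replacing every free $I_t$ by one of its children. There are at most $2^JQ^\varepsilon\le Q^{2\varepsilon}$ sub-boxes.

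We choose $r$ sub-boxes in turn. At each step we forbid every child already used in any coordinate, and every child that equals, or is an ancestor of, one of $I_1,\dots,I_n$. At most $(r+1)J$ children of each $I_t$ are forbidden. By maximality, replacing $s$ coordinates of $I$ by children gives a box $I'$ with $|z(I')|\le Y^{-s}|z(I)|$. By inclusion–exclusion, the sum of $z$ over the permitted sub-boxes therefore has modulus at least
$$\big(2-(1+(r+1)J/Y)^J\big)|z(I)|\ge|z(I)|/2.$$
So some permitted sub-box $I'$ has $|z(I')|\ge Q^{-3\varepsilon}|z(I)|$, and we choose it.

The two rules ensure that the children used in different steps are disjoint. Thus the sets $q_0\mathcal M_l$ of integers contained in the chosen sub-boxes form a sunflower. (If no coordinate is free, every $\mathcal M_l$ equals $\{1\}$.) At most $Q^{2+2\varepsilon r}$ sunflowers can arise in this way. ∎

Below, $\sum\pm b_l$ means $b_1+\dots+b_r-b_{r+1}-\dots-b_{2r}$.

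**Lemma 4.2.** *Let $G(x)=\sum_be(bx)\sum_{q\in\mathcal R^\flat(Q)}G_{b,q}(x)$, where $b$ runs over a finite subset of $\mathbb T$ and $G_{b,q}$ has all its frequencies in $H_q^*$. Put*
$$s_b(q_0,a)^2=\sum_{q:\,q_0\mid q}\ \mathbb E_{x\equiv a\,(q_0)}|G_{b,q}(x)|^2.$$
*Then, for every finite positive measure $\mu$ on $\mathbb Z$,*
$$\int|G|^{2r}d\mu\le Q^{O(\varepsilon r)}\max_{q_0,a}\sum_{b_1,\dots,b_{2r}}\ \prod_{l=1}^{2r}s_{b_l}(q_0,a)\sum_{\zeta\in\mathcal H^\flat(Q^{2r})}\Big|\widehat\mu\Big(\zeta+\sum\pm b_l\Big)\Big|.$$

*Proof.* Apply Lemma 4.1 at each $x$. It then suffices to fix a sunflower and a class $a$ modulo $q_0$, and to bound the integral of
$$1_{x\equiv a\,(q_0)}\prod_{l\le r}\Big|\sum_be(bx)G_b^l(x)\Big|^2,\qquad\text{where }G_b^l=\sum_{m\in\mathcal M_l}G_{b,q_0m}.$$
When we expand the product, the coefficient of $e(x\sum\pm b_l)$ is the periodic function $\Phi=1_{x\equiv a\,(q_0)}\prod_{l\le r}G_{b_l}^l\overline{G_{b_{r+l}}^l}$. Its frequencies lie in $\mathcal H^\flat(Q^{2r})$, and its Fourier coefficients are at most $\|\Phi\|_{L^1}$ in modulus.

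On the class of $a$, the $r$ factors of $\Phi$ are independent by the Chinese remainder theorem, and the functions $G_{b,q_0m}$ with distinct $m$ are orthogonal. Cauchy–Schwarz therefore gives $\|\Phi\|_{L^1}\le\prod_{l\le 2r}s_{b_l}(q_0,a)$. ∎

Write $\mu_{d,a}=d\,1_{a+d\mathbb Z}\,\mu$.

**Lemma 4.3.** *Let $\mu$ be a probability measure with $|\widehat\mu|\le Q^{-6r}$ on $\mathcal H(Q^{3r})\setminus\{0\}$. Suppose that $|F|\le e^r$, and that $\int|F|\,d\mu_{d,a}\le1$ for all $d\in\mathcal R^\flat(Q)$ and all $a$. Then $\|\widehat{F\mu}\|_{\mathcal H^\flat(Q)}\le Q^{O(\varepsilon)}$.*

*Proof.* For squarefree $q_0$, the formula for Ramanujan sums gives
$$\sum_{\zeta\in H_{q_0}^*}\widehat{F\mu}(\xi+\zeta)e(\zeta a)=\sum_{d\mid q_0}\pm\,\widehat{F\mu_{d,a}}(\xi).\tag{4.4}$$
Let $E(d,a)$ be the sum of $|\widehat{F\mu_{d,a}}(\zeta)|^2$ over those $\zeta\in\mathcal H^\flat(Q/d)$ whose denominator is coprime to $d$. Choose $d\in\mathcal R^\flat(Q)$ and $a$ to maximize $E=E(d,a)$. Let $G(x)=\sum\widehat{F\mu_{d,a}}(\zeta)e(\zeta x)$, summed over the same $\zeta$. Hölder's inequality gives
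$$E=\int F\overline G\,d\mu_{d,a}\le2\|G\|_{L^{2r}(\mu_{d,a})}.$$

Apply Lemma 4.2 to $G$ and $\mu_{d,a}$, with the single point $b=0$. By (4.4) for the measure $\mu_{d,a}$ and the maximality of $E$, every $s_0(q_0,a')$ is at most $2^JE^{1/2}$. The sum of $|\widehat{\mu_{d,a}}|$ over $\mathcal H^\flat(Q^{2r})$ is at most $2Q$. Hence $E\le Q^{O(\varepsilon)}E^{1/2}$. The lemma follows, since $E(1,0)\le E$. ∎

## 5. Main term extraction

Let $M$ be large and let $3MV\le n_0\le4MV$. Suppose that the family $(\psi_q)$ of $(V,n_0)$ is $w$-admissible, with $w\ge C$. Let $\kappa$ be the number of solutions modulo $V$ of $P(y)\equiv n_0$. For $|n|\le2M$ put
$$\nu(n)=\frac1\kappa\sum_{y\in\mathbb N:\ P(y)=n_0+Vn}P'(y),\qquad\Psi_Q(n)=\sum_{q\le Q}\psi_q(n),$$
and let both functions vanish for other $n$. Throughout this section $f,g,h$ are $1$-bounded, with $f,h$ supported in $[-M,M]$ and $g$ supported in $[-2M,2M]$.

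**Proposition 5.1.** *If $\log(QV)\le(\log M)^c$, then $|\Lambda_\nu(f,g,h)-\Lambda_{\Psi_Q}(f,g,h)|\lesssim Q^{-c}M^2$.*

For $QV\le M^c$, the classical circle method gives $\|\nu\|_{\ell^1}\lesssim M$ and
$$\|\widehat\nu-\widehat{\Psi_Q}\|_{\infty}\lesssim V^CQ^{-c}M.\tag{5.2}$$
Indeed, suppose that $\xi=\zeta+\eta$, where $\zeta$ has denominator at most $Q$ and $|\eta|\le Q/M$. By partial summation, both transforms at $\xi$ equal $\widehat{\bar\nu}(\zeta)\sum_{|n|\le2M}e(-\eta n)+O(M^{1-c})$. At every other $\xi$ both are $O(V^CQ^{-c}M)$. For $\widehat\nu$ this is Weyl's inequality, applied on each class of $y$ modulo $V$.

We also need the following result, which is part of [KKL, Theorem 1.2].

**Theorem 5.3.** *Let $\beta$ be the leading coefficient of $P$, let $0<\delta<1/10$, and let $X\ge\exp(\log^C(1/\delta))$ be an integer. Suppose that $F_0,F_1,F_2$ are $1$-bounded, supported in $[0,X)^2$, and satisfy*
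$$\Big|\sum_{s,t}\mathbb E_{0\le y\le(X/\beta)^{1/k}-1}F_0(s,t)F_1(s+P(y),t)F_2(s,t+P(y))\Big|\ge\delta X^2.$$
*Then $|\sum_{s,t} F_0(s,t)b_1(s)b_2(t)|\ge\exp(-\log^C(1/\delta))X^2$ for some $1$-bounded $b_1,b_2$.*

**Corollary 5.4.** *Let $0<\delta<1/10$, $V\le1/\delta$ and $\log M\ge\log^C(1/\delta)$. If $|\Lambda_\nu(f,g,h)|\ge\delta M^2$, then $\|\widehat g\|_\infty\ge\exp(-\log^C(1/\delta))M$.*

*Proof.* Cut the supports of $f$ and $h$ into intervals of length $c\delta M$. On each pair of intervals the weight $P'(y)$ is constant up to a factor $1+O(c\delta)$. Restrict $f$ and $h$ to a suitable pair. Define $f'(2Vx-n_0)=f(x)$, $g'(Vx)=\overline{g(x)}$ and $h'(2Vx+n_0)=h(x)$, with these functions vanishing elsewhere. Then
$$\Big|\sum_{u\in\mathbb Z,\,y\in\mathbb N}f'(u-P(y))g'(u)h'(u+P(y))\Big|\ge\delta^C(MV)^{1+1/k}.$$
Take $X=100MV$. On $[0,X)^2$ let $F_0=g'(s-t)1_{X/4\le t<X/2}$, $F_1=h'(s-t)$ and $F_2=f'(s-t)$. Theorem 5.3 applies with $\delta^C$ in place of $\delta$, and the sum in its conclusion is at most $X\|\widehat g\|_\infty$. ∎

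Define $\mathcal B_\psi(y)=M^{-1}\sum_xf(x)h(y-x)\psi(y-2x)$, so that $\Lambda_\psi(f,g,h)=M\langle\mathcal B_\psi,g\rangle$. We would like to apply Corollary 5.4 with $g=\mathcal B_\nu-\mathcal B_{\Psi_Q}$. The weight $\Psi_Q$ is signed and may have large $L^1$-norm, so we first have to show that this $g$ is essentially bounded.

**Lemma 5.5.** *If $Q\ge C$ and $M\ge Q^C$, then*
$$\sum_y\big(|\mathcal B_{\Psi_Q}(y)|-(\log Q)^C\big)_+\lesssim M\exp(-(\log Q)^c).$$

*Proof.* Suppose first that $\psi_q=0$ unless $q$ is squarefree. We prove the bound with a large constant $T$ in place of $(\log Q)^C$. Let $r=\lceil(\log Q)^c\rceil$ and $Y=\{|\mathcal B_{\Psi_Q}|>T\}$. If $|Y|\le e^{-r}M$, we estimate the terms $q\le e^{r/4}$ trivially and the others by Proposition 3.9. This gives $\sum_Y|\mathcal B_{\Psi_Q}|\lesssim e^{-cr}M$, as required.

We show that $|Y|>e^{-r}M$ is impossible. Put $Q_*=e^{Cr}$ and $w'=r^C$. Start with the class modulo $\prod_{w<p\le w'}p$ in which $Y$ is densest. Pass to a subclass of odd index at most $Q_*$ for as long as this doubles the density of $Y$. We stop at a class modulo some odd $Z\le\exp(r^C)$, in which $Y$ has density $\beta\gtrsim e^{-r}$. Let $g=\mathcal B_{\Psi_Q}/|\mathcal B_{\Psi_Q}|$ on the part of $Y$ in this class, and let $g=0$ elsewhere. Then
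$$\Lambda_{\Psi_Q}(f,g,h)\ge T\beta M^2/Z.$$

Replace $\Psi_Q$ by $\phi\Psi'$, where
$$\phi=\prod_{p\mid Z}(1+\psi_p)\ge0,\qquad\Psi'=\sum_{q\le Q,\ (q,Z)=1}\psi_q.$$
By Proposition 3.9 the error is $O(Q^{-c}M^2)$. This is $O(\beta M^2/Z)$ if the exponent defining $r$ is small enough. By (2.3), the new form is a combination of forms at length $M'=M/Z$, with nonnegative coefficients summing to $Z$. Their families are $w'$-admissible. Their middle functions are supported on sets of density $O(\beta)$ in every class of odd modulus at most $Q_*$.

Each of these forms is $O(\beta M'^2)$. For the term $q=1$ this is trivial, and for $q>Q_*$ it follows from Proposition 3.9. For a dyadic range $(Q'/2,Q']$ with $w'\le Q'\le Q_*$, use (3.7) with $D=r+10$ and a chain of intervals. Lemma 4.3, applied to $c/\beta$ times each modulation of the middle function, bounds the supremum in (3.7) by $\beta Q'^{O(\varepsilon)}$. So this range contributes $O(Q'^{-c}\beta M'^2)$. Altogether $T\lesssim1$, which is a contradiction for large $T$.

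In general, Proposition 3.9 lets us replace $\Psi_Q$ by $\sum_{q_1,q_2\le Q}\psi_{q_1q_2}$, with an $\ell^1$-error of $O(Q^{-c}M)$ in $\mathcal B_{\Psi_Q}$. Fix $q_2$ and split $x$ into classes $a$ modulo $q_2$. On each class of $y$, the contribution of $q_2$ is an average over $a$ of $\psi_{q_2}(y-2a)$ times a function of the kind just treated, at length $M/q_2$. It is therefore $O(\|\psi_{q_2}\|_{L^1})$, up to an error of $\ell^1$-norm $O(\|\psi_{q_2}\|_{L^1}e^{-cr}M)$. We finish by summing with (2.2). ∎

*Concluding the proof of Proposition 5.1.* Call a quantity *small* if it is $O(\exp(-(\log M)^c))$. Put $Q'=\exp(\sqrt{\log M})$ and $\mathcal E=\mathcal B_\nu-\mathcal B_{\Psi_{Q'}}$. By Proposition 3.9, it suffices to show that $\|\mathcal E\|_{\ell^1}/M$ is small.

By (5.2), $\|\widehat{\mathcal E}\|_\infty/M$ is small. Let $\mathcal E'$ be obtained from $\mathcal E$ by truncating its modulus at $(\log M)^C$. Since $\mathcal B_\nu$ is bounded, Lemma 5.5 shows that $\|\mathcal E-\mathcal E'\|_{\ell^1}/M$ is small. Hence $\|\widehat{\mathcal E'}\|_\infty\le\sigma M$ for some small $\sigma\geq1/Q'$. Now
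$$M\|\mathcal E'\|_{\ell^2}^2\le M\langle\mathcal E,\mathcal E'\rangle=\Lambda_\nu(f,\mathcal E',h)-\sum_{q\le Q'}\Lambda_{\psi_q}(f,\mathcal E',h).$$
The first term is a small multiple of $M^2$ by Corollary 5.4. The same is true of the sum over $q>\sigma^{-1/4}$, by Proposition 3.9. Each remaining term is $O(q\sigma M^2)$ by Parseval. Thus $\|\mathcal E'\|_{\ell^2}^2/M$ is small, and hence so is $\|\mathcal E\|_{\ell^1}/M$. ∎

## 6. The major arcs for spread functions

In this section $L$ is a large integer and $e^{-L}\le\gamma\le1$. We are given a $(\tau,K)$-chain with $\tau\le e^{-L^6}$ and $K\ge L^2$, and a $w$-admissible family with $w\ge L^C$. A quantity is *negligible* if it is $O(\tau^ce^{CL^4})$.

**Definition 6.1.** A function $f:\mathbb Z\to[0,e^L]$ is *spread* if, for all $x_0\in\mathbb Z$, all $i,j\le K$ and all $u,v:\mathbb Z\to[0,1]$,
$$\iint f(x_0+x+y)u(x)v(y)\,d\mu_i(x)d\mu_j(y)\le(1+\gamma)\int u\,d\mu_i\int v\,d\mu_j+\tau.$$

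Translates of a spread function $f$ are spread, and $\int f\,d\mu_i\le1+2\gamma$ for $i<K$. Also, for each $v:\mathbb Z\to[0,1]$,
$$\int f(x+y)v(y)\,d\mu_j(y)\le(1+\gamma)\int v\,d\mu_j+\tau^{1/2}\tag{6.2}$$
outside a set of $x$ of $\mu_i$-measure at most $\tau^{1/2}$. To see this, take $u$ to be the indicator of the exceptional set. Put
$$\bar\Lambda_\psi(f,g,h)=\frac{\Lambda_\psi(f1_{B_0},g1_{B_1},h1_{B_0})}{|B_0||B_1|}.$$

**Proposition 6.3.** *Let $f,g,h$ be spread, and suppose that $\int f\,d\mu_0$, $\int g\,d\mu_1$ and $\int h\,d\mu_0$ are at least $1-5\gamma$. Then*
$$\sum_{q\le e^{L^2}}\bar\Lambda_{\psi_q}(f,g,h)=1+O\big(L^C(\gamma+w^{-c})\big).$$

The key step is the next lemma.

**Lemma 6.4.** *Let $w\le Q\le e^{L^2}$. Take a squarefree forest at a scale $j<K$ with $|\Xi|\le Q^{30L}$, and write $\sigma_b(f)=\|\widehat{f\mu_j}\|_{T_b}$. Then $\sum_b\sigma_b(f)^3\le Q^{O(\varepsilon)}$ for every spread $f$.*

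*Proof.* Write $\mu=\mu_j$ and $\mu'=\mu_{j+1}$, and let $r=L$. Put
$$G(x)=\sum_b\sigma_b(f)\sum_{\xi\in T_b}\widehat{f\mu}(\xi)e(\xi x).$$
By Hölder's inequality, $\sum_b\sigma_b(f)^3=\int f\overline G\,d\mu\lesssim\|G\|_{L^{2r}(\mu)}$. We apply Lemma 4.2, and fix the maximizing $q_0$ and $a$.

For $d\mid q_0$ let $f_d=d^{1/2}1_{a+d\mathbb Z}f$. Then $|\widehat{f\mu_{d,a}}(\xi)|=\|\widehat{f_d\mu}\|_{\xi+H_d}$. Since $\mathcal D_b$ is divisor-closed, (4.4) gives
$$s_b(q_0,a)\le\sigma_b(f)\sum_{d\mid q_0}\sigma_b(f_d)\le2^J\sum_{d\mid q_0}\sigma_b(f_d)^2.$$
Each point lies in at most $Q^\varepsilon$ trees. So, for some divisors $d_1,\dots,d_{2r}$ of $q_0$,
$$\int|G|^{2r}d\mu\le Q^{O(\varepsilon r)}\sum_{\zeta\in\mathcal H^\flat(Q^{4r})}\ \sum_{\xi_1,\dots,\xi_{2r}\in\Xi}\Big|\widehat\mu\Big(\sum\pm\xi_l-\zeta\Big)\Big|\prod_l|\widehat{f_{d_l}\mu}(\xi_l)|^2.$$

Fix $\zeta$. The tuples with $\sum\pm\xi_l-\zeta\notin S_j$ make a negligible contribution. For $\mathbf x\in\mathbb Z^{2r}$ put $F_{\mathbf x}(y)=\prod_lf_{d_l}(x_l+y)$. For each of the other tuples, translating all variables by a common $y\in B_{j+1}$ and using (3.2) gives, up to a negligible error,
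$$\prod_l\widehat{f_{d_l}\mu}(\pm\xi_l)=\int e\Big(-\sum\pm\xi_lx_l\Big)\,\widehat{F_{\mathbf x}\mu'}(\zeta)\,d\mu^{\otimes2r}(\mathbf x).$$
The functions $f_d$ are real, so the signs do not affect the modulus of the left side. Because the points of $\Xi$ are separated, Bessel's inequality applies to these characters in $L^2(\mu^{\otimes2r})$. It yields
$$\int|G|^{2r}d\mu\le Q^{O(\varepsilon r)}\Big(1+\int\|\widehat{F_{\mathbf x}\mu'}\|^2_{\mathcal H^\flat(Q^{4r})}\,d\mu^{\otimes2r}(\mathbf x)\Big).$$

Let $\Omega(\mathbf x)=\sum_{y\bmod q_0}\prod_ld_l1_{x_l+y\equiv a\,(d_l)}$. Then $\int\Omega\,d\mu^{\otimes2r}\le2Q$, and $F_{\mathbf x}(y)\le\Omega(\mathbf x)^{1/2}\prod_lf(x_l+y)$.

Fix a residue class of modulus at most $Q^{4r}$. Apply (6.2) to $x_1,\dots,x_{2r}$ in turn, taking $v(y)$ at step $l$ to be the indicator of the class times $\prod_{l'<l}e^{-L}f(x_{l'}+y)$. A union bound shows that, outside a set of $\mathbf x$ of negligible measure,
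$$\int\prod_lf(x_l+y)\,d\mu'_{d',a'}(y)\le5^r\qquad\text{for all }d'\le Q^{4r}\text{ and all }a'.$$
For these $\mathbf x$ we apply Lemma 4.3, with $Q^{4r}$ and $2L^2$ in place of $Q$ and $r$. It gives
$$\|\widehat{F_{\mathbf x}\mu'}\|^2_{\mathcal H^\flat(Q^{4r})}\le Q^{O(\varepsilon r)}\Omega(\mathbf x).$$
The exceptional $\mathbf x$ make a negligible contribution. Therefore $\int|G|^{2r}d\mu\le Q^{O(\varepsilon r)}$. ∎

**Lemma 6.5.** *If $f,g,h$ are spread, then the sum of $|\bar\Lambda_{\psi_q}(f,g,h)|$ over squarefree $1<q\le e^{L^2}$ is $O(w^{-c})$.*

*Proof.* Fix a dyadic range $(Q/2,Q]$ with $w\le Q\le e^{L^2}$. Let $F=f1_{B_0}|B_0|^{-1/2}$ and $H=h1_{B_0}|B_0|^{-1/2}$. Apply (3.6), with $D=10L$, to $e^{-L}F$, $e^{-L}g\mu_1$ and $e^{-L}H$. After rescaling, the additive error is at most $1/Q$.

Recall that $|\widehat{\mu_j}|\ge1/2$ on $S_{j-1}$, and that $\mu_0,\mu_1$ are almost invariant under $B_j$. Up to negligible errors, Parseval's identity gives
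$$\int_{S_{j-1}}\|\widehat F\|_{T_b+\eta}^2\,d\eta\le4\sum_x\sigma_b(F(x+\cdot))^2=4\int\sigma_b(f(x+\cdot))^2d\mu_0(x),$$
and the same holds for $H$. Likewise, (3.2) and Minkowski's inequality give
$$\sup_{\eta\in S_{j-1}}\|\widehat{g\mu_1}\|_{T_b+\eta}\le\int\sigma_b(g(x+\cdot))\,d\mu_1(x).$$
Now use Hölder's inequality, and apply Lemma 6.4 to every translate of $f$, $g$ and $h$. The range contributes at most $Q^{-1/32+O(\varepsilon)}$, and we sum over $Q$. ∎

**Lemma 6.6.** *If $f,g,h$ are spread, then*
$$|\bar\Lambda_1(f,g,h)-1|\lesssim\delta:=\gamma+\Big|1-\int f\,d\mu_0\Big|+\Big|1-\int g\,d\mu_1\Big|+\Big|1-\int h\,d\mu_0\Big|.$$

*Proof.* We use the following inequality for real functions on probability spaces:
$$\mathbb E_{t,t'}\big(\mathbb E_xu(t,x)v(t',x)\big)^r\le\Big(\mathbb E_{t_1,t_2}\big(\mathbb E_xu(t_1,x)u(t_2,x)\big)^r\;\mathbb E_{t_1',t_2'}\big(\mathbb E_xv(t_1',x)v(t_2',x)\big)^r\Big)^{1/2}.\tag{6.7}$$
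It follows by expanding the power and applying Cauchy–Schwarz in the $r$ copies of $x$.

Let $r=2L$, $i\in\{1,2\}$, and
$$K_f(t,t')=\int(f-1)(x+t)\,(f-1)(x+t')\,d\mu_0(x).$$
By (6.2), $K_f\le4\delta$ outside a set of negligible $\mu_i\otimes\mu_i$-measure. The kernel $K_f$ is positive semidefinite, so $\iint K_f^{r+1}d\mu_id\mu_i\ge0$. Since $r+1$ is odd, the negative part of $K_f$ has $L^{r+1}$-norm at most that of the positive part. Hence $\|K_f\|_{L^r(\mu_i\otimes\mu_i)}\lesssim\delta$. The same holds for $K_h$.

Let $\phi(y)=\int(f-1)(x)\,(h-1)(y-x)\,d\mu_0(x)$. With negligible error we may write $y=t+t'$, where $t\in B_1$ and $t'\in B_2$, and translate $x$ by $t$. Then (6.7) gives $\|\phi\|_{L^r(\mu_1)}\lesssim\delta$. Up to a negligible error,
$$\bar\Lambda_1(f,g,h)=\int g\cdot\Big(\phi+\int f\,d\mu_0+\int h\,d\mu_0-1\Big)d\mu_1.$$
Hölder's inequality completes the proof. ∎

*Concluding the proof of Proposition 6.3.* Fix a powerful $q_2\in\mathcal R(e^{L^2})$ and use (2.3) with $u=q_2$. The sets $\{x:q_2x\in B_i\}$ form a $(\tau^{1/2},K)$-chain, and all the functions $f^{(a)},g^{(a)},h^{(a)}$ are spread along it. The proofs above are unaffected when $\tau$ is replaced by $\tau^{1/2}$. Up to a negligible error,
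$$\bar\Lambda_{\psi_{q_1q_2}}(f,g,h)=\mathbb E_{a,a'\le q_2}\,\psi_{q_2}(a'-a)\,\bar\Lambda_{\psi_{q_1}^{(a'-a)}}\big(f^{(a)},g^{(a+a')},h^{(a')}\big),$$
where the right side refers to the new chain. By Lemma 6.5, the terms with $q_1>1$ contribute $O(w^{-c}\|\psi_{q_2}\|_{L^1})$.

The means of the functions $f^{(a)}$ are at most $1+2\gamma$, and their average over $a$ is at least $1-6\gamma$. So on average they differ from $1$ by $O(\gamma)$. The same holds for $g$ and $h$. Since $q_2$ is odd, each of $a$, $a'$ and $a+a'$ is uniform modulo $q_2$ when $a'-a$ is fixed. By Lemma 6.6, the term $q_1=1$ therefore equals $1_{q_2=1}+O(\gamma\|\psi_{q_2}\|_{L^1})$. Summing over $q_2$ with (2.2) proves the proposition. ∎

## 7. Bohr sets and the proof of the main theorem

It remains to find a chain along which $A$ is spread. A *Bohr set* of length $X$, radius $\rho$ and rank $d=|\Gamma|+1$ is
$$B=\{n\in\mathbb Z:|n|\le\rho X,\ \|\theta n\|\le\rho\text{ for all }\theta\in\Gamma\},$$
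where $\|\cdot\|$ is the distance to $\mathbb Z$. We always start from a radius at most $1/100$. Let $B[t]$ be the dilate of $B$ with radius $t\rho$. We call $B$ *regular* if $\big||B[1+t]|/|B|-1\big|\le100d|t|$ for $|t|\le1/(100d)$.

The standard arguments [TV, §4.4] show that $|B|\ge(\rho/2)^dX$, and that $B[t]$ is regular for some $t\in[1/2,1]$. We write $B\langle s\rangle$ for a regular dilate $B[t]$ with $e^{-s}/2\le t\le e^{-s}$.

A *$\Delta$-refinement* of $B$ is a regular Bohr set obtained by adding at most $\Delta$ frequencies and multiplying the radius by a factor in $[e^{-\Delta},1]$. Let $\operatorname{d}_\Delta(E;B)$ be the supremum of the densities of $E$ on translates of $\Delta$-refinements of $B$. Below, $\ell$ is a large integer.

**Theorem 7.1.** *Let $B$ have rank at most $e^\ell$ and length $X$. Let $A_1,A_2,S\subseteq[-X/20,X/20]$ be nonempty sets of integers with $|A_2+B|\le e^\ell|A_2|$ and $|S|\le e^\ell|A_1|$. Then there is an $\ell^C$-refinement $B^*$ of $B$ such that, for all $t\in B^*$ and independent uniform $a_i\in A_i$,*
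$$\big|\mathbb P(a_1-a_2+t\in S)-\mathbb P(a_1-a_2\in S)\big|\le1/\ell.$$

This is the almost-periodicity theorem of Schoen and Sisask [SS, Theorem 5.4], applied in $\mathbb Z/\lceil X\rceil\mathbb Z$. Rounding the frequencies to multiples of $1/\lceil X\rceil$ changes the radii only by bounded factors. Their assumption $|A_1|\le|S|$ can be arranged by adding points near $X/2$ to $S$.

**Lemma 7.2.** *There is a constant $C_0$ such that the following holds. Let $B$ be regular of rank at most $e^\ell$, and let $B'=B\langle20\ell\rangle$ and $r=\ell^3$. Suppose that $\operatorname{d}_{\ell^{C_0}}(E;B)\le\beta$, where $\beta\ge e^{-3\ell}$. Then the function $K(t,t')=\mathbb E_{x\in B}1_E(x+t)1_E(x+t')$ satisfies*
$$\mathbb E_{t,t'\in B'}K(t,t')^r\le(1+1/\ell)^r\beta^{2r}.$$

*Proof.* Suppose not, and let $B''=B\langle\ell^5\rangle$. By regularity, for some $t_0\in B'$ the average of $K^r$ over $B'\times(t_0+B'')$ is at least $\frac12(1+1/\ell)^r\beta^{2r}$. Put
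$$S=\{n\in B'-t_0-B'':K(n,0)\ge(1+\tfrac1{3\ell})\beta^2\}.$$
By regularity again, $K(t,t')\le(1+\frac1{2\ell})\beta^2$ on this product set whenever $t-t'\notin S$.

Choose $x_1,\dots,x_r\in B$ independently at random. Let $A_1$ and $A_2$ be the intersections of $\bigcap_l(E-x_l)$ with $B'$ and with $t_0+B''$. Let $\alpha_1,\alpha_2$ be their relative densities, and let $\pi=\mathbb P(a_1-a_2\notin S)$. Then
$$\mathbb E\,\alpha_1\alpha_2(1-100\ell\pi)\ge\Big(\tfrac12(1+\tfrac1\ell)^r-100\ell(1+\tfrac1{2\ell})^r\Big)\beta^{2r}\ge\beta^{2r}.$$
So some choice has $\alpha_1\alpha_2\ge\beta^{2r}$ and $\pi\le1/(100\ell)$.

Apply Theorem 7.1 to $B\langle2\ell^5\rangle$, with $\ell^5$ in place of $\ell$. The average of $K(a_1-a_2+t,0)$ over $a_i\in A_i$ and $t\in B^*$ is at least $(1-\frac1{50\ell})(1+\frac1{3\ell})\beta^2>\beta^2$. On the other hand, the hypothesis gives $\mathbb E_{t\in B^*}K(n+t,0)\le\beta^2$ for every $n$. This is a contradiction. ∎

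**Lemma 7.3.** *Let $B$ have rank at most $e^\ell/2$, and let $B',B''$ be regular dilates of $B$ by factors in $[e^{-\ell},1]$. Put $\Delta=\ell^{C_0+8}$, and suppose that $\operatorname{d}_\Delta(E;B)\le\beta$, where $\beta\ge e^{-\ell}$. Then, for all $Y_1\subseteq B'$ and $Y_2\subseteq B''$,*
$$\langle1_{Y_1}*1_{Y_2},1_E\rangle\le(1+C/\ell)\beta|Y_1||Y_2|+e^{-\ell}|B'||B''|.$$

*Proof.* If $|Y_1|\ge e^{-2\ell}|B'|$, then $Y_1$ has density at least $e^{-2\ell}/2$ on some translate of $B\langle20\ell\rangle$. Pass to a translate of an $\ell^{C_0+4}$-refinement for as long as this multiplies the density by at least $1+1/\ell$. We stop within $\ell^3$ steps, at a translate of some Bohr set $B^1$. Remove from $Y_1$ the piece $Z_1$ lying in this translate, and start again.

Apart from a remainder of size at most $e^{-2\ell}|B'|$, this partitions $Y_1$ into pieces $Z_1$ with
$$\beta_1:=|Z_1|/|B^1|\ge e^{-3\ell},\qquad\operatorname{d}_{\ell^{C_0+4}}(Z_1;B^1)\le(1+1/\ell)\beta_1.$$
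For each piece, partition $Y_2$ in the same way, starting from $B^1\langle20\ell\rangle$ and using $\ell^{C_0}$-refinements. This gives pieces $Z_2$, of density $\beta_2$ in translates of Bohr sets $B^2$. The remainders contribute at most $e^{-\ell}|B'||B''|$. It suffices to treat one pair of pieces, and after translating we may assume that $Z_i\subseteq B^i$.

Every $\ell^{C_0}$-refinement of $B^2$ is an $\ell^{C_0+4}$-refinement of $B^1$. So Lemma 7.2 applies on $B^2$ to all translates of $Z_1$ and of $Z_2$. For any $z$, and for $t,t'\in B^2\langle20\ell\rangle$,
$$\frac{1_{Z_1}*1_{Z_2}(z+t+t')}{|B^2|}=\mathbb E_{x\in B^2}1_{Z_1}(z+t-x)1_{Z_2}(x+t')+O(e^{-18\ell}).$$
By (6.7) with $r=\ell^3$, the $L^r$-norm of this expression in $(t,t')$ is at most $(1+C/\ell)\beta_1\beta_2$. Only points $z\in B^+=B^1[1+3e^{-20\ell}]$ contribute. Summing over them and using Hölder's inequality, we obtain
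$$\langle1_{Z_1}*1_{Z_2},1_E\rangle\le(1+C/\ell)\beta_1\beta_2|B^2|\,|B^+|^{1/r}|E\cap B^+|^{1-1/r}\le(1+C/\ell)\beta|Z_1||Z_2|.$$
The last step uses that $B^1$ is a $\Delta$-refinement of $B$, and in particular is regular. ∎

Finally, we need Schmidt's recurrence theorem in the form given in [LSS, Appendix B]. For real $\theta_1,\dots,\theta_d$ and $Y\ge1$, there is a positive integer $v\le Y$ with
$$\max_i\|v^{k!}\theta_i\|\lesssim dY^{-c/d^2}.\tag{7.4}$$

*Proof of Theorem 1.3.* Let $A$ be free of the pattern, with $|A|\ge5e^{-L}N$ for a large integer $L$. For a large constant $C_1$, put
$$\ell=w=L^{C_1},\qquad\tau=e^{-L^7},\qquad K=L^2,\qquad\Delta=\ell^{C_0+8}.$$
We assume that $\log N\ge\Delta^C$ and derive a contradiction. This shows that $\log N\le L^{O(1)}$, which proves the theorem.

*Step 1: a set with no density increment.* A *frame of order $i$* is a set $a+U\cdot B$ such that:

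- $U$ divides a $k!$-th power not exceeding $e^{i\Delta^{12}}$;
- $B$ is a regular Bohr set of rank at most $i\Delta$, radius in $[e^{-i\Delta},1/100]$ and length at least $N/U$.

The set $A$ has density at least $e^{-L}$ on some frame of order $1$. Densities cannot exceed $1$. So there is a frame $a+U\cdot B$, of some order $i\le\ell^2$, on which $A$ has density $\alpha\ge e^{-L}$, such that $A$ has density at most $(1+1/\ell)\alpha$ on every frame of order $i+1$. Let $U^*$ be the associated $k!$-th power, and let $\Gamma$ be the frequency set of $B$.

*Step 2: the chain.* By (7.4) there is $v$ with $\log v\lesssim\Delta^{11}$ such that $\|v^{k!}(U^*/U)\theta\|\le e^{-\Delta^7}$ for all $\theta\in\Gamma$. Take $W$ from Lemma 2.4, and put
$$V=U^*v^{k!}W,\qquad\widetilde B=\{n:(V/U)n\in B\}.$$
Then $\widetilde B$ is a Bohr set with the same rank and radius as $B$, and its length is at least $N/V$. For $0\le j\le K$, let $B_j$ be a regular dilate of $\widetilde B$ by a factor in $[\tau^{3j+3}/2,\tau^{3j+3}]$.

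Let $M_1=\lceil e^{\Delta^6}\rceil$. By the choice of $v$, we have $[-M_1,M_1]\subseteq\widetilde B[\tau^{3K+6}]$. It follows from regularity that $(B_j)$ is a $(\tau,K)$-chain. Put $M=\max B_0$. The lower bound for the size of Bohr sets gives $M\ge N^{1/2}$ and $|B_1|\ge e^{-\Delta^4}M$.

*Step 3: the functions.* Apply Lemma 2.4 to $U^*v^{k!}$, and choose $n_0\in[3MV,(3M+1)V)$ in the resulting class. Then $n_0/U\in B[4\tau^3]$. For $a'\in a+U\cdot B$ define
$$f(x)=\frac{1_A(a'-n_0+2Vx)}\alpha,\qquad g(x)=\frac{1_A(a'+Vx)}\alpha,\qquad h(x)=\frac{1_A(a'+n_0+2Vx)}\alpha.$$

If $B^*$ is a $\Delta$-refinement of $\widetilde B$, then all translates of $V\cdot B^*$ and $2V\cdot B^*$ are frames of order $i+1$. Lemma 7.3 extends by convexity from sets $Y_1,Y_2$ to $[0,1]$-valued functions. It therefore shows that $f,g,h$ are spread, with $\gamma=C/\ell$.

By the regularity of $B$, each of $\int f\,d\mu_0$, $\int g\,d\mu_1$ and $\int h\,d\mu_0$ has average $1+O(\tau)$ over $a'$. Each is also at most $1+2\gamma$. So we may fix $a'$ for which all three are at least $1-5\gamma$.

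*Step 4: the count.* A nonzero term of $\bar\Lambda_\nu(f,g,h)$ would give a progression in $A$ with difference $n_0+V(z-x)=P(y)>0$. Hence $\bar\Lambda_\nu(f,g,h)=0$. Let $Q_1=e^{\Delta^5}$. Since $\log V\le\Delta^{14}$, Proposition 5.1 applies and gives
$$\Big|\sum_{q\le Q_1}\bar\Lambda_{\psi_q}(f,g,h)\Big|\lesssim e^{3L+2\Delta^4}Q_1^{-c}=o(1)\qquad\text{as }L\to\infty.$$

Next, partition $\mathbb Z$ into intervals of length $M_1$. By regularity, at most $2|B_j|/M_1$ of them meet $B_j$. Split $f1_{B_0}$ and $g1_{B_1}$ accordingly, and apply Proposition 3.9 to each pair of intervals. This gives
$$\sum_{e^{L^2}<q\le Q_1}|\bar\Lambda_{\psi_q}(f,g,h)|\lesssim e^{3L-cL^2}=o(1).$$

It follows that $\sum_{q\le e^{L^2}}\bar\Lambda_{\psi_q}(f,g,h)=o(1)$. But if $C_1$ is large enough, Proposition 6.3 shows that this sum is $1+o(1)$. This contradiction completes the proof. ∎

**Remark 7.5.** The exponent $\chi_P$ produced by the proof is small, and we have not tried to optimize it. Behrend's sets [Be] show that it cannot exceed $1/2$. Sections 3 and 6 rely on the Fourier expansion of a three-term count, so the argument does not cover polynomial corners or longer progressions.
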